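\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ord}{ord}
\let\phi=\varphi
\let\epsilon=\varepsilon
\renewcommand{\labelenumi}{(\roman{enumi})}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Koszul property and Poincar\'e series]{Koszul property and Poincar\'e series of affine monoid algebras}
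\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the resolution of the residue field over an affine monoid
algebra. We prove that no algorithm decides whether a projective
monomial curve is Koszul, and that the characteristics in which it
fails to be Koszul can form any recursively enumerable set of primes.
Moreover, the Hilbert series of every finitely presented graded ring is
encoded in the Poincar\'e series of a normal affine monoid algebra. In
particular, such algebras can have transcendental Poincar\'e series.
\end{abstract}

\maketitle

\section{Introduction}

A graded algebra $R$ over a field $K$ comes with two basic free
resolutions: the finite one of $R$ over a polynomial ring, and the
usually infinite one of $K$ over $R$. For the rings of combinatorial
commutative algebra both are governed by simplicial homology.
Hochster's formula \cite{Ho} describes the first for Stanley-Reisner
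rings. Bruns, Koch and R\"omer \cite{BKR} extended it to toric face
rings supported on fans, a class containing the positive affine monoid
algebras, and they studied the initial ideals of these rings. The
corresponding formula for the second resolution is due to Laudal and
Sletsj\o e \cite{LS}: over a monoid algebra, the Betti numbers of $K$
are those of the open intervals in the divisibility order of the monoid.

For Stanley-Reisner rings the second resolution is well understood.
Such a ring is Koszul exactly when its ideal is quadratic \cite{Fr}, and
its Poincar\'e series is rational \cite{Ba}. For monoid algebras much
less is known. By Peeva, Reiner and Sturmfels \cite{PRS}, a homogeneous
monoid algebra is Koszul if and only if all intervals of the monoid are
Cohen-Macaulay over $K$. These are infinitely many conditions, and in
practice one looks for a quadratic Gr\"obner basis instead; see
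\cite[Chapter 7]{BG}. Roos and Sturmfels \cite{RS} showed that it need
not exist in the toric coordinates. They also found a projective
monomial curve with irrational Poincar\'e series, and Fr\"oberg and Roos
\cite{FR} found an affine one. On the other hand, rationality holds for
generic toric rings \cite{GPW}, for normal monoids of rank $2$
\cite{LS}, and for some normal simplicial monoids \cite{BD}.

Three questions arise. Is there a finite test for the Koszul property
of a monoid algebra? Does the property depend on the field? Does
normality force the Poincar\'e series to be rational? To our knowledge
all three were open, and we answer them in this paper. For a finite set
$A\subset\N$ containing $0$, let $K[A]=K[uv^a:a\in A]$ be the
homogeneous coordinate ring of the associated projective monomial curve.

\begin{thmA}
Let $\Nc\subseteq\N$ be recursively enumerable. From a program
enumerating $\Nc$ one can compute a set $A$ such that, for every field
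$K$, the ring $K[A]$ is Koszul if and only if no element of $\Nc$ is
zero in $K$.
\end{thmA}

Thus the Koszul property is undecidable already for monomial curves,
and there is a monomial curve that is Koszul in characteristic $0$ and
in no positive characteristic. In the second theorem $P$ denotes the
Poincar\'e series and $H$ the Hilbert series.

\begin{thmB}
Let $G$ be the quotient of a free associative ring
$\Z\langle g_1,\dots,g_n\rangle$, $\deg g_i>0$, by finitely many
homogeneous relations of positive degree. Then there exist a normal
simplicial affine monoid $S$ and $a,b\in\Q(t)$, $b\ne0$, such that for
every field $K$
$$
1/P_{K[S]}(t)=a(t)+b(t)H_{G\otimes K}(t^{12}).
$$
\end{thmB}

In particular, a normal affine monoid algebra, and even the ring of
invariants of a finite abelian group, can have a transcendental
Poincar\'e series.

For arbitrary algebras, irrationality and undecidability go back to
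Anick \cite{An82,An85}, and Roos \cite{Ro} gave commutative algebras
whose resolutions stay linear for arbitrarily long. The idea of encoding
noncommutative algebras in trivial extensions of Artinian rings belongs
to this circle of work; see \cite{AG,Ja}. The difficulty in the monoid
case is that all multigraded components must have dimension at most
$1$, and normality adds a convexity constraint. Sections \ref{curves}
and \ref{normal} reduce both theorems to Artinian quotients of monoid
algebras. Section \ref{matrices} constructs such a quotient from any
matrix of linear forms over a tensor product of free algebras. In
Section \ref{main} we choose the matrices.

The curves of Theorem A are not normal, and the monoids of Theorem B
need not be homogeneous. We do not settle the questions for rings that
have both properties. Our terminology follows \cite{BG} for monoids and
\cite{PP} for Koszul algebras.

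\section{Truncated monoid algebras and monomial curves}\label{curves}

Let $R$ be a finitely generated, positively graded commutative
$K$-algebra with graded maximal ideal $\mm$. For a finitely generated
graded module $U$ we set
$$
P^R_U(s,t)=\sum_{i,j}\dim_K\Tor_i^R(U,K)_j\,s^jt^i,\qquad P_R=P^R_K.
$$
We omit $s$ when $s=1$; the resulting series depends only on the local
ring $R_\mm$. A standard graded algebra is \emph{Koszul} if
$\Tor^R_i(K,K)$ is concentrated in degree $i$ for all $i$. In this case
$\Ext_R(K,K)$ is the quadratic dual algebra and $P_R(t)=1/H_R(-t)$. An
algebra defined by a Gr\"obner basis of quadrics is Koszul. We also use
the following standard facts.
\begin{enumerate}
\item[(F1)] If $x\in\mm\setminus\mm^2$ is a nonzerodivisor of degree
$j$, then $P_R(s,t)=(1+s^jt)P_{R/(x)}(s,t)$; see \cite[\S3.3]{Av}.
\item[(F2)] The $\Ext$ algebra of a fibre product $B\times_KC$ is the
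free product of $\Ext_B(K,K)$ and $\Ext_C(K,K)$. Hence
$1/P_{B\times_KC}=1/P_B+1/P_C-1$; see \cite{Mo} or \cite[Chapter 3]{PP}.
\item[(F3)] For a trivial extension one has
$P_{Q\ltimes U}=P_Q/(1-tP^Q_U)$; see \cite{Gu}. This holds for the
series in both variables.
\end{enumerate}

Let $\Gamma\cong\Z^r$, $r>0$, be a lattice with a homomorphism
$\deg\colon\Gamma\to\Z$. Let $V$ be a finite set of elements of degree
$1$ that generates $\Gamma$, and let $M=\N V$. A \emph{truncation} is a
finite set $D$ with $V\subset D\subset M$ such that $M\setminus D$ is an
ideal of $M$. We let $K[D]$ be the quotient of $K[M]$ by this ideal. It
is a standard graded Artinian algebra with basis $D$.

\begin{prop}\label{curve}
From a truncation $D$ one can compute a finite set $A\subset\N$ and
$f\in\Q(t)$ such that for every field $K$:
\begin{enumerate}
\item $K[A]$ is Koszul if and only if $K[D]$ is Koszul;
\item $(1+t)/P_{K[A]}(t)=1/P_{K[D]}(t)+f(t)$.
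\end{enumerate}
\end{prop}

\begin{proof}
Take a homomorphism $\Gamma\to\Z$ that is injective on the elements of
$M$ of degree at most $\max\deg D$, and add a large multiple of $\deg$.
The result $\pi$ is positive on $V$, and each $d\in D$ is the only
element of $M$ with image $\pi(d)$. We identify $D$ with $\pi(D)$.
Choose an integer $m>\max D$, and put
$$
N=2m,\qquad J=\pi(M\setminus D)\cup[m,\infty),\qquad
A=\{0\}\cup V\cup(J\cap[0,N]),
$$
where intervals consist of integers. The monoid generated by $A$ is the
disjoint union $D\cup J$, and $J$ is an ideal in it.

For $n\in D\cup J$ let $\ord n$ be the least number of summands in a
representation of $n$ by elements of $A$. The ring
$\overline R=K[A]/(u)$ has a basis of elements $[n]$ of degree $\ord n$.
One has $[n][n']=[n+n']$ if $\ord(n+n')=\ord n+\ord n'$, and
$[n][n']=0$ otherwise. A representation of $d\in D$ involves no element
of $J$, so $\ord d=\deg d$. For $q\ge2$, every integer in $((q-1)N,qN]$
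is a sum of $q$ elements of $[m,N]$. Therefore
$\ord j=\lceil j/N\rceil$ for $j\in J$.

Let $B$ and $\overline J$ be the spans of $D$ and $J$. If $d,d'\in D$
and $d+d'\in J$, then $d+d'<N$, and so $[d][d']=0$. Thus $B$ is a
subalgebra isomorphic to $K[D]$. Moreover, $\overline J$ is an ideal,
and $C=K\oplus\overline J$ is a standard graded subalgebra.

We claim that $C$ is Koszul. The element $[N]$ is a nonzerodivisor on
$C$. The ring $C/([N])$ vanishes in degrees $\ge3$, and in degree $2$ it
has the basis
$$
[N+i]=[m][m+i],\qquad 0<i<m,\quad i\notin J.
$$
Every other product of two generators is either $0$, or does not involve
$[m]$ and equals one of these. So, for a reverse lexicographic order
with $[m]$ last, all other quadratic monomials lie in the initial ideal.
They generate all cubic monomials. Hence $C/([N])$ is defined by a
quadratic Gr\"obner basis, and the claim follows from (F1).

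Now filter $\overline R$ by the subspaces $C+B_{\le i}$, $i\ge0$. This
filtration is multiplicative, and the associated graded algebra is
$B\times_KC$. The induced filtration of the cobar complex is finite in
each internal degree. It gives a multiplicative spectral sequence from
$\Ext_{B\times_KC}(K,K)$ to $\Ext_{\overline R}(K,K)$ that preserves
internal degrees. By (F2) and the claim, its first page is generated by
$\Ext_B(K,K)$ and $\Ext^1_C(K,K)$. The elements of $\Ext^1_C(K,K)$ are
permanent cycles because they have internal degree $1$. Those of
$\Ext_B(K,K)$ are permanent cycles by naturality: the projection
$\overline R\to\overline R/\overline J=B$ is filtered, and the spectral
sequence of $B$, filtered by degree, degenerates. Thus all differentials
vanish, and $P_{\overline R}(s,t)=P_{B\times_KC}(s,t)$. Both assertions
follow from (F1) and (F2), with $f(t)=H_C(-t)-1$.
\end{proof}

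\section{Convex truncations and normal monoids}\label{normal}

For a truncation $D$ consider the full-dimensional polytope
$$
\Pi=\{\lambda\in\Hom(\Gamma,\R):\lambda\ge0\text{ on }V,\
\lambda\le1\text{ on }D\}.
$$
Its interior $\Pi^\circ$ is given by $0<\lambda<1$ on $D\setminus\{0\}$.
We call $D$ \emph{convex} if it satisfies two conditions:
\begin{enumerate}
\item[(C1)] If $\gamma\in\Gamma\cap\R_+V$ and $\lambda(\gamma)\le1$ for
all $\lambda\in\Pi$, then $\gamma\in D$.
\item[(C2)] If $d,d'\in D\setminus\{0\}$ and $d+d'\in D$, then there is
$\mu\in\Hom(\Gamma,\Z)$ with $\mu\ge0$ on $V$ and $\mu(d')=0<\mu(d)$.
\end{enumerate}
We write $\{x\}\in[0,1)$ for the fractional part of $x$.

\begin{lem}\label{half}
Let $D$ be convex and $\gamma\in\Gamma$, $\gamma\neq0$. Then
$\{\lambda(\gamma)\}>1/2$ for some $\lambda\in\Pi^\circ$.
\end{lem}

\begin{proof}
If $\gamma\notin\R_+V$, then some $\lambda\in\Pi^\circ$ takes a small
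negative value on $\gamma$. Let $\gamma\in\R_+V$. If $2\gamma\in D$,
then $\gamma\in D$ by (C1), contradicting (C2). So (C1) yields
$\lambda\in\Pi^\circ$ with $\lambda(2\gamma)>1$, and a suitable multiple
$c\lambda$, $0<c\le 1$, has the required property.
\end{proof}

The next proof passes to a limit of finite subgroups of a torus. This
device is familiar from Lawrence's work \cite{La} and its applications
to lattice simplices.

\begin{prop}\label{simplicial}
For every convex truncation $D$ there exist a normal simplicial affine
monoid $S$ and $e\in\N$ such that for every field $K$
$$
(1+t)^{\operatorname{rank}S}/P_{K[S]}(t)=1/P_{K[D]}(t)-et.
$$
\end{prop}

\begin{proof}
Let $p$ be a large prime and $G_p=\Gamma/p\Gamma$. We may regard $D$ as
a subset of $G_p$. Call a nonzero $\lambda\in\frac1p\Hom(\Gamma,\Z)$
\emph{admissible} if $\lambda\ge0$ on $V$ and $\lambda<1$ on $D$. Let
$\lambda_1,\dots,\lambda_n$ be the admissible forms. For $g\in G_p$ put
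$b(g)=(\{\lambda_i(g)\})_i\in[0,1)^n$, and let
$$
S=\bigl(\Z^n+b(G_p)\bigr)\cap\R_+^n.
$$
This is a normal simplicial affine monoid of rank $n$.

Fix linearly independent integral forms $\mu_1,\dots,\mu_r$ that are
nonnegative on $V$. For large $p$ they are independent modulo $p$, and
all $\mu_i/p$ and $2\mu_i/p$ are admissible. So $b(g)$ has at least two
nonzero coordinates whenever $g\ne0$. It follows that $b$ is injective
and that the unit vectors are minimal generators of $S$. The algebra
$K[S]$ is free over the polynomial ring they generate. Its reduction $B$
modulo these $n$ elements has a basis $[g]$, $g\in G_p$. One has
$[g][h]=[g+h]$ if
\begin{equation}\label{nocarry}
\{\lambda(g)\}+\{\lambda(h)\}<1\qquad\text{for all admissible }\lambda,
\end{equation}
and $[g][h]=0$ otherwise.

We claim that, for large $p$, nonzero elements $g,h$ satisfy
\eqref{nocarry} if and only if they are the classes of $d,d'\in D$ with
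$d+d'\in D$. Then $B=K[D]\times_K(K\oplus W)$ with $W^2=0$, and the
proposition follows from (F1) and (F2) with $e=\dim W=p^r-|D|$.

The ``if'' part is clear. Suppose that for infinitely many $p$ there is
a counterexample $(g_1,g_2)$ to the converse; we suppress its dependence
on $p$. Put $g_3=-g_1-g_2$. Then $g_3\ne0$ by \eqref{nocarry}. Let $N_p$
be the kernel of
$$
\Gamma\oplus\Z^2\to G_p,\qquad(\gamma,i,j)\mapsto\gamma+ig_1+jg_2.
$$
After passing to a subsequence, each element of $\Gamma\oplus\Z^2$ lies
in almost all $N_p$ or in only finitely many. The elements of the first
kind form a finitely generated group $N$ with $N\cap\Gamma=0$.

Let $\T=\Hom(\Gamma,\R/\Z)$, and view $\Pi^\circ$ as an open subset of
$\T$. Let $H$ and $H_p$ be the annihilators of $N$ and $N_p$ in
$\T\times(\R/\Z)^2$. Then $H_p$ consists of the points
$(\lambda,\lambda(g_1),\lambda(g_2))$ with $p\lambda=0$, and
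$H_p\subset H$ for large $p$. Each nontrivial character of $H$ is
nontrivial on $H_p$ for large $p$. By Weyl's criterion the $H_p$ become
equidistributed in $H$, so they eventually meet any given nonempty open
subset. The projection $H\to\T$ is surjective, hence open. We denote its
kernel by $H_0$, and we write $(\lambda,x_1,x_2)$ for a point of $H$,
with $x_3=-x_1-x_2$.

For $i\ne j$, the inequality $\{x_i\}+\{x_j\}>1$ means that
$x_1,x_2,x_3$ are nonzero and that their fractional parts have sum $2$.
This condition is open and symmetric. Thus \eqref{nocarry} gives
\begin{equation}\label{limit}
\{x_i\}+\{x_j\}\le1\qquad\text{for $i\ne j$, at all points of $H$ over
}\Pi^\circ.
\end{equation}

\emph{Step 1: $H_0=0$.} Suppose that all $x_i$ are nonzero at a point of
$H_0$. Then their fractional parts have sum $2$ at this point or at its
negative. Since $H\to\T$ is open and $0\in\Pi$, this contradicts
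\eqref{limit}. So at each nonzero point of $H_0$ exactly one $x_i$
vanishes.

Assume that different coordinates vanish at two such points $y,y'$. Then
the third coordinate vanishes at $y+y'$ and at $y-y'$, and so $H_0$
contains $\{0,1/2\}^2$. We can therefore translate any point of $H$ over
$\Pi^\circ$ by an element of $\{0,1/2\}^2$ so that
$\{x_1\},\{x_2\}\ge1/2$. By \eqref{limit}, the character $2x_1$ vanishes
on a nonempty open subset of $H$. Hence $x_1$ has finite order on $H$.
This forces $g_1=0$ for large $p$, a contradiction.

Consequently a single $x_i$ vanishes on all of $H_0$. Then
$x_i=\lambda(\gamma)$ on $H$ for some $\gamma\in\Gamma$. For large $p$
the element $g_i$ is the class of $\gamma$, so $\gamma\ne0$. Choose
$\lambda$ as in Lemma \ref{half}, and let $j\ne i$. If $H_0\ne0$, the
values of $x_j$ on the fibre over $\lambda$ form a coset of a nonzero
subgroup of $\R/\Z$. One of them satisfies $\{x_j\}\ge1/2$, contrary to
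\eqref{limit}.

\emph{Step 2.} By Step 1 there are nonzero
$\gamma_1,\gamma_2,\gamma_3\in\Gamma$ with sum $0$ such that
$x_i=\lambda(\gamma_i)$ on $H$, and $g_i$ is the class of $\gamma_i$ for
large $p$. Let $O$ be the open cone of forms that are positive on $V$.
By \eqref{limit}, applied to small multiples, no form in $O$ is negative
on two of the $\gamma_i$.

At least two of the $\gamma_i$ lie in $\R_+V$. Suppose, for example,
that $\gamma_1,\gamma_2\notin\R_+V$. Then $\gamma_1$ takes both signs on
$O$, so its zero hyperplane meets $O$. On this intersection $\gamma_2$
and $\gamma_3$ are nonnegative by continuity, and they have sum $0$. So
all $\gamma_i$ are proportional. Two of them are then negative on one
side of the hyperplane, which is impossible.

Let $d,d'$ be two of the $\gamma_i$ that lie in $\R_+V$. If
$\lambda(d+d')>1$ for some $\lambda\in\Pi^\circ$, we scale $\lambda$
until this value is only slightly larger than $1$, and contradict
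\eqref{limit}. Thus $d,d',d+d'\in D$ by (C1). Since $(g_1,g_2)$ is a
counterexample, we may assume $d=\gamma_2$ and $d'=\gamma_3$. Take $\mu$
from (C2). For large $p$ the form $\lambda=\mu/p$ is admissible, and
$\{\lambda(g_1)\}+\{\lambda(g_2)\}=1$. This contradicts \eqref{nocarry}
and proves the claim.
\end{proof}

\section{Truncations associated with matrices}\label{matrices}

Let $X$ be the disjoint union of finite nonempty sets $X_1,\dots,X_k$,
and let
$$
\Lambda=\Z\langle X_1\rangle\otimes\dots\otimes\Z\langle X_k\rangle,
\qquad\Lambda_K=\Lambda\otimes K,
$$
with all $x\in X$ in degree $1$. A matrix $\phi$ over $\Lambda$ acts on
column vectors and defines a map $\phi_K$ of free right
$\Lambda_K$-modules.

\begin{thm}\label{gadget}
Let $\phi$ be a matrix of linear forms over $\Lambda$, and let
$\ell=4k$. One can compute a convex truncation $D$ and $f,g\in\Z[t]$,
$g\ne0$, such that for every field $K$:
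\begin{enumerate}
\item $K[D]$ is Koszul if and only if $\phi_K$ is injective;
\item $1/P_{K[D]}(t)=f(t)-g(t)H_{\Ker\phi_K}(t^\ell)$.
\end{enumerate}
\end{thm}

The construction replaces each variable by a word, so that all variables
acquire the same multidegree. It then replaces each term of $\phi$ by a
long zigzag path, so that all basis elements have different
multidegrees.

Write the entries of $\phi$ as sums of terms $\pm x$, $x\in X$. By
adding $x-x$ to some entries we may assume that every row and every
column contains a term. Number all terms by $e=1,\dots,n$. Let term $e$
be $\epsilon_ex^e$, with $\epsilon_e=\pm1$ and $x^e\in X$, and let it
lie in row $\alpha_e$ and column $\beta_e$. Put $L=2n+\ell$.

We introduce two kinds of \emph{letters}. For each $x\in X$ there are
\emph{word letters} $x_1,\dots,x_\ell$. In addition there are
\emph{markers}: one $\rho_\alpha$ for each row, one $\kappa_\beta$ for
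each column, $\zeta_2,\dots,\zeta_L$, and $\eta_j$ for $j\in\Z/2n\Z$.
The letters are partitioned into \emph{blocks}. For $s=1,\dots,k$, the
$x_j$ with $x\in X_s$ form a block $Y_s$. Each marker forms a block by
itself.

Let $\Gamma$ be the lattice generated by the letters and one further
element $o$, subject to the relations that $x_1+\dots+x_\ell$ is the
same element $w$ for all $x\in X$. Letters have degree $1$, and
$\deg o=3$. The coefficient $h$ of $o$ and the coefficients of the
markers are well-defined linear forms on $\Gamma$. We call the latter
\emph{marker coordinates}.

To the term $e$ we assign two sequences of letters:
\begin{align*}
(y_{e,0},\dots,y_{e,L})&=(\eta_{2e+1},\ \rho_{\alpha_e},\
 x^e_1,\dots,x^e_\ell,\ \eta_{2e+2},\dots,\eta_{2e+2n}),\\
(z_{e,1},\dots,z_{e,L})&=(\kappa_{\beta_e},\zeta_2,\zeta_3,\dots,\zeta_L)
 \quad\text{or}\quad(\zeta_2,\kappa_{\beta_e},\zeta_3,\dots,\zeta_L).
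\end{align*}
The choice in the second line will be used later to adjust a sign. The
\emph{path} of $e$ is the sequence
$c_{e,0},r_{e,1},c_{e,1},\dots,c_{e,L},r_{e,L+1}$ in $\Gamma$ defined by
$c_{e,0}=o-\kappa_{\beta_e}$ and
\begin{equation}\label{incidence}
c_{e,i}=y_{e,i}+r_{e,i+1}\quad(0\le i\le L),\qquad
c_{e,i}=z_{e,i}+r_{e,i}\quad(1\le i\le L).
\end{equation}
Its first point depends only on $\beta_e$. Its last point
$$
r_{e,L+1}=o+\sum_i\zeta_i-\sum_j\eta_j-w-\rho_{\alpha_e}
$$
depends only on $\alpha_e$. Let $D_1$ be the set of all $r_{e,i}$ and
$D_2$ the set of all $c_{e,i}$. Their elements have degrees $1$ and $2$,
respectively. Let $D_0$ be the set of sums of letters that use at most
one letter from each block. Finally, put
$$
V=\{\text{letters}\}\cup D_1,\qquad D=D_0\cup D_1\cup D_2.
$$

\begin{lem}\label{paths}
\begin{enumerate}
\item On $D_1\cup D_2$ each marker coordinate takes its values in
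$\{0,1\}$ or in $\{-1,0\}$. The marker coordinates separate the elements
of $D_1$, and also those of $D_2$.
\item The only equations $c=y+r$ with $c\in D_2$, $r\in D_1$ and a
letter $y$ are those in \eqref{incidence}.
\item $D$ is a truncation, and $K[D]=Q\ltimes U$. Here $Q$ is the tensor
product of the rings $K[Y]/(Y)^2$ over all blocks $Y$, and
$U=U_1\oplus U_2$ is the $Q$-module with basis $D_1\cup D_2$ whose
nonzero products with letters are given by \eqref{incidence}.
\end{enumerate}
\end{lem}

\begin{proof}
For $\gamma\in D_1\cup D_2$ let $I(\gamma)\subset\Z/2n\Z$ be the set of
$j$ for which the $\eta_j$-coordinate is $-1$. Let $\tau(\gamma)$ be $1$
plus the sum of the $\kappa$- and $\zeta$-coordinates. Then
$\tau(c_{e,i})=\tau(r_{e,i+1})=i$. The set $I$ is empty at the first
point of a path and full at the last point. At all other points of the
path of $e$ it is a nonempty proper arc beginning at $2e+1$, and so it
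determines $e$. First points are separated by their
$\kappa$-coordinates, and last points by their $\rho$-coordinates. Since
each marker is used at most once along a path, (i) follows.

For (ii) let $c=c_{e,i}$ and $r=r_{e',j}$. If $i=0$, then comparison of
$\tau$ shows that $j=1$ and that $y$ is neither a $\kappa$ nor a
$\zeta$. So $\beta_{e'}=\beta_e$ and $c=c_{e',0}$, as required. Now let
$i\ge1$. The set $I(r)$ contains $I(c)$ and has at most one more
element. If $I(r)$ is full, then $j=L+1$ and $y$ is an $\eta$. Hence
$i=L$ and $\alpha_{e'}=\alpha_e$, which gives $r=r_{e,L+1}$. Otherwise
$I(c)$ arises from the arc $I(r)$ by deleting at most one endpoint. So
it begins at $2e'+1$ or $2e'+2$. By parity $e'=e$, and comparison of
$\tau$ gives $j\in\{i,i+1\}$.

Every element of $D_0$ has a unique representation as a sum of letters,
since each side of a nontrivial relation contains a whole word
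$x_1,\dots,x_\ell$. Comparing $h$ and $\deg$, we see that an element of
$D_2$ can only split into a letter and an element of $D_1$. Thus $D$
contains all summands in $\N V$ of its elements, and (iii) follows from
(ii).
\end{proof}

\begin{lem}\label{convex}
The truncation $D$ is convex.
\end{lem}

\begin{proof}
A linear form on $\Gamma$ is given by its value at $o$ and by values on
the letters such that all words have the same total. Let $\nu=\deg-h$.
This form has the value $1$ on the letters and on $D_2$, and it vanishes
on $D_1$.

We first verify (C2). If $d+d'\in D_2$, then $\mu=h$ or $\mu=\nu$ works.
Otherwise $d,d'\in D_0$, and we choose a letter $y$ occurring in $d$. If
$y$ is a marker, take its coordinate. If $y=x_i$, choose an index
$j\le\ell$ that is not the index of a word letter in $d'$; this is
possible since $\ell>k$. Give the value $1$ to $y$ and to all $x'_j$
with $x'\ne x$, and the value $0$ to the other letters. In both cases,
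adding a multiple of $h$ makes the form nonnegative on $V$.

Now let $\gamma$ satisfy the hypothesis of (C1). Since $h\in\Pi$, we
have $h(\gamma)\in\{0,1\}$.

Suppose that $h(\gamma)=1$. Let $\mu$ be nonnegative on the letters, and
let $m$ be its maximum on $D_2$. Then $\mu\le m$ on $D_1$ as well, and
$h+\epsilon(\mu-mh)\in\Pi$ for small $\epsilon>0$. Hence
$\mu(\gamma)\le m$. Taking $\mu=\nu$ gives $\nu(\gamma)\in\{0,1\}$. If
$\nu(\gamma)=0$, then $\gamma$ lies in the convex hull of $D_1$. If
$\nu(\gamma)=1$, we may add multiples of $\nu$ to $\mu$, so the
inequality holds for every linear form $\mu$. Then $\gamma$ lies in the
convex hull of $D_2$. The marker coordinates of $\gamma$ are integers,
and by Lemma \ref{paths}(i) those of the elements of $D_1$ (or of $D_2$)
are distinct vertices of a unit cube. Hence $\gamma\in D_1\cup D_2$.

Suppose that $h(\gamma)=0$. Then $\gamma$ is a nonnegative real
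combination of letters. By moving multiples of $w$ we can arrange that
all words but one contain a letter with coefficient $0$. Since
$\gamma\in\Gamma$, all coefficients are then integers. If
$\gamma\notin D_0$, it therefore has a summand $y+y'$ with two letters,
possibly equal, from the same block. It is enough to find
$\lambda\in\Pi$ with $\lambda(y+y')>1$. Since $\lambda(o)$ is free, we
need nonnegative values on the letters such that $\lambda\le1$ on $D_0$
and such that $\lambda$ varies by at most $1$ on $D_1\cup D_2$. Letters
not mentioned below receive the value $0$.

If $y=y'$ is a marker, give it the value $1$ and use Lemma
\ref{paths}(i). Otherwise let $y=x_i$ and $y'=x'_j$, where
$x,x'\in X_s$ and $i\le j$.

If $i=j$, give the value $2/3$ to all letters of index $i$ in $Y_s$, and
$2/(3\ell)$ to all word letters outside $Y_s$. Then $\lambda<5/6$ on
$D_0$. All paths start at the same value, and along each of them
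$\lambda$ decreases by a total of $2/3$.

If $i<j$, put $\theta=1+1/\ell$. Give the value $\theta/2$ to all
letters of index $i$ or $j$ in $Y_s$, the value $\theta/\ell$ to all
word letters outside $Y_s$, and the value $1/\ell$ to $\zeta_{i+2}$. On
$D_0$ we get $\lambda\le\theta(1/2+k/\ell)=3\theta/4<1$. Again all paths
start at the same value. Along each path the decreases add up to
$\theta$. There is a single increase, by $1/\ell$, between the word
letters of indices $i$ and $i+1$. The decreases before it total at least
$1/\ell$, and so do those after it. Thus $\lambda$ never exceeds its
starting value and never falls more than $1$ below it. Finally,
$\lambda(y+y')=\theta>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gadget}]
The algebra $Q$ is Koszul. Its dual $E=\Ext_Q(K,K)$ is generated by the
letters, subject to $yy'=-y'y$ for letters in different blocks. The
exact sequence $0\to U_2\to U\to U_1\to0$ has a connecting homomorphism
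$$
\Phi\colon E^{D_2}=\Ext_Q(U_2,K)\longrightarrow\Ext_Q(U_1,K)=E^{D_1}.
$$
It is $E$-linear, and we use right modules, as we may since
$E\cong E^{\mathrm{op}}$. Up to a common sign, its entry in position
$(r,c)$ is the letter $y$ if $c=y+r$, and it is $0$ if there is no such
letter. The cokernel of $\Phi$ gives the linear part of $\Ext_Q(U,K)$,
and the kernel gives the rest. Thus $U$ has a linear resolution if and
only if $\Phi$ is injective, and
$$
P^Q_U(t)=(|D_1|-t|D_2|)H_E(t)+(1+t)H_{\Ker\Phi}(t).
$$
By (F3), $K[D]$ is Koszul if and only if $\Phi$ is injective, and
\begin{equation}\label{PD}
\frac1{P_{K[D]}(t)}=\frac1{H_E(t)}-t|D_1|+t^2|D_2|
-t(1+t)\frac{H_{\Ker\Phi}(t)}{H_E(t)}.
\end{equation}
Note that $1/H_E(t)=\prod_Y(1-|Y|t)$ is a polynomial.

It remains to compute $\Ker\Phi$. The algebra $E$ has a basis of
monomials, with one word from each block. The markers are normal
nonzerodivisors, so we may invert them. Write $v_{e,i}$ for the
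component of $v\in E^{D_2}$ at $c_{e,i}$; then $v_{e,0}=v_{\beta_e}$
depends only on $\beta_e$. By Lemma \ref{paths}, the equation $\Phi v=0$
consists of
\begin{align}
y_{e,i-1}v_{e,i-1}+z_{e,i}v_{e,i}&=0&&\text{for all $e$ and }1\le i\le L,
\label{inner}\\
\sum_{\alpha_e=\alpha}y_{e,L}v_{e,L}&=0&&\text{for all }\alpha.
\label{outer}
\end{align}
Put $\zeta=\zeta_2\cdots\zeta_L$, $\eta=\eta_1\cdots\eta_{2n}$,
$\tilde x=x_\ell\cdots x_1$ and
$u_\beta=\zeta^{-1}\kappa_\beta^{-1}v_\beta$. The equations
\eqref{inner} give
$$
v_{e,i}=(-1)^iz_{e,i}^{-1}y_{e,i-1}\cdots z_{e,1}^{-1}y_{e,0}\,v_{\beta_e}.
$$
No $y_{e,i}$ is a $\kappa$ or a $\zeta$. Hence all $v_{e,i}$ lie in $E$
if and only if all $u_\beta$ do. Moreover,
$$
y_{e,L}v_{e,L}=\pm\,\rho_{\alpha_e}\,\eta\,\tilde x^e\,u_{\beta_e},
$$
with a sign that does not depend on $K$. Interchanging $z_{e,1}$ and
$z_{e,2}$ reverses the order of three anticommuting factors, and so it
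changes this sign. We now fix the order so that the sign is
$\epsilon_e$. Then \eqref{outer} says that $\tilde\phi u=0$, where
$\tilde\phi$ arises from $\phi$ by the substitution $x\mapsto\tilde x$.

Since $\ell$ is even, this substitution defines a homomorphism
$\Lambda_K\to E$. It makes $E$ a free left $\Lambda_K$-module: a basis
consists of the monomials in which no block word begins with an
$\tilde x$. Thus $\Ker\tilde\phi=\Ker\phi_K\otimes_{\Lambda_K}E$, and
$$
H_{\Ker\Phi}(t)=t^L\,H_{\Ker\phi_K}(t^\ell)\,H_E(t)
\prod_{s=1}^k(1-|X_s|t^\ell).
$$
Together with \eqref{PD} and Lemma \ref{convex}, this proves the
theorem.
\end{proof}

\section{Koszul property and Poincar\'e series}\label{main}

We first remove the linearity assumption by a homogeneous form of
Higman's linearization trick. Suppose that the entries in column $\beta$
of $\phi$ are homogeneous of degree $\delta_\beta\ge1$. We grade the
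source of $\phi$ by giving its $\beta$-th basis element the degree
$\delta_\beta-1$.

\begin{lem}\label{linear}
One can compute a matrix $\phi'$ of linear forms over
$\Lambda\otimes\Z[z]$ such that
$\Ker\phi'_K\cong\Ker\phi_K\otimes K[z]$ as graded vector spaces, for
every field $K$.
\end{lem}

\begin{proof}
Take an unknown $v_{\beta,w}$ for each column $\beta$ and each word $w$
in $X$ of length less than $\delta_\beta$. Impose the equations
$zv_{\beta,xw}=xv_{\beta,w}$. For each row of $\phi$ impose one more
equation, obtained by replacing every monomial $xw$ in column $\beta$ by
$xv_{\beta,w}$. The solutions of the first set of equations are
$v_{\beta,w}=z^{\delta_\beta-1-|w|}wu_\beta$ with
$u_\beta\in\Lambda_K[z]$. The second set then reads $\phi u=0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
We use register machines \cite{Mi}. The set $\Nc$ is the set of numbers
printed by a machine that never stops, and the machine can be computed
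from any program enumerating $\Nc$. It has registers $1,\dots,k-1$ and
finitely many states, and it starts in a state $q_0$ with all registers
$0$. Each state $q$ carries one of the following instructions:
\begin{enumerate}
\item increase register $i$ by $1$ and go to $q'$;
\item if register $i$ is $0$, go to $q'$; otherwise decrease it by $1$
and go to $q''$;
\item print the content of register $i$, reset it to $0$, and go to
$q'$.
\end{enumerate}

Let $X_i=\{a_i,b_i\}$ for $i=1,\dots,k$. The word $a_i^nb_i$ will
represent the content $n$ of register $i$, and the last factor of
$\Lambda$ will count the steps. Let $F$ be the free right
$\Lambda$-module with a basis element $e_q$ for each state and a further
basis element $f_q$ for each state of type (iii). According to the type
of $q$ we introduce the rules
\begin{align*}
\text{(i)}\quad&e_q\to e_{q'}a_ia_k;\\
\text{(ii)}\quad&e_qb_i\to e_{q'}b_ia_k,\qquad e_qa_i\to e_{q''}a_k;\\
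\text{(iii)}\quad&e_qa_i\to e_q+f_q,\qquad e_qb_i\to0,\qquad
 f_qa_i\to f_q,\qquad f_qb_i\to e_{q'}b_ia_k.
\end{align*}
A rule may be multiplied on the right by any monomial $w$ of $\Lambda$.
The rules (iii) transform $e_qa_i^nb_i$ into $n\,e_{q'}b_ia_k$. Put
$\sigma=e_{q_0}b_1\cdots b_k$. If after $s$ steps the machine is in
state $q$ with register contents $n_1,\dots,n_{k-1}$, then the rules
transform $\sigma w$ into
\begin{equation}\label{run}
m_s\,e_q\,a_1^{n_1}b_1\cdots a_{k-1}^{n_{k-1}}b_{k-1}\,a_k^sb_k\,w,
\end{equation}
where $m_s$ is the product of the numbers printed so far.

Let $\phi$ be the matrix whose columns are $\sigma$ and the differences
of the two sides of the rules. We claim that $\phi_K$ is injective if
and only if all $m_s$ are nonzero in $K$. If $m_s=0$ in $K$, then
$\sigma$ is a combination of the other columns by \eqref{run}.

Conversely, suppose that all $m_s$ are nonzero in $K$, and consider a
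relation among the columns. Let $u\in\Lambda_K$ be the coefficient of
$\sigma$. The \emph{height} of a monomial is its degree in $X_k$. Every
monomial of $F$ is a right multiple of at most one left hand side, in at
most one way. Every rule either raises the height by $1$, or preserves
the height and lowers the degree. Thus for each $T$ there is a
well-defined $K$-linear map $\pi_T$ on $F\otimes K$ that applies the
rules to monomials of height less than $T$ for as long as possible.

Choose $T$ larger than the heights of all monomials that occur in the
summands of our relation. Then $\pi_T$ kills the contributions of the
rules, so $\pi_T(\sigma u)=0$. For each monomial $w$ of $u$ the element
$\pi_T(\sigma w)$ has the form \eqref{run}. It is nonzero, and it
determines $w$: delete in the $i$-th word everything up to and including
the first $b_i$. Hence $u=0$. If the remaining relation were nontrivial,
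we could choose among the occurring multiples of left hand sides one of
least height, and of largest degree for this height. It could not
cancel. This proves the claim.

Now homogenize the columns of $\phi$ with a new central variable. This
affects neither injectivity nor its failure. Lemma \ref{linear}, Theorem
\ref{gadget} and Proposition \ref{curve} produce the set $A$, and all
these steps are effective.
\end{proof}

\begin{cor}
\begin{enumerate}
\item Let $K$ be any field. No algorithm decides, given a finite set
$A\subset\N$ containing $0$, whether $K[A]$ is Koszul.
\item A set of primes is recursively enumerable if and only if it is the
set of characteristics in which $K[A]$ fails to be Koszul, for some $A$.
\item There is a set $A$ such that $K[A]$ is Koszul exactly when
$\operatorname{char}K=0$. Its ideal has no quadratic Gr\"obner basis
over any field, in any coordinates.
\end{enumerate}
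\end{cor}

\begin{proof}
(i) Given a Turing machine, let $\Nc=\{0\}$ if it halts, and
$\Nc=\emptyset$ otherwise. By Theorem A a test for the Koszul property
would solve the halting problem.

(ii) One implication is Theorem A. For the other, each space
$\Tor_i^{K[A]}(K,K)_j$ over a finite prime field is computable from the
bar complex. So we can enumerate the primes for which one of these
spaces with $i\ne j$ is nonzero.

(iii) Take for $\Nc$ the set of all primes. In positive characteristic
there is nothing more to prove. Suppose that in characteristic $0$ there
is a quadratic Gr\"obner basis after a change of coordinates. We take it
monic. The coordinate change and its inverse, the basis, and the
identities that verify generation and Buchberger's criterion are all
defined over a finitely generated $\Z$-algebra. Reduction modulo a
maximal ideal gives a quadratic Gr\"obner basis over a finite field, a
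contradiction.
\end{proof}

\begin{rem}
In terms of the criterion of \cite{PRS}, all intervals of the monoid in
(iii) are Cohen-Macaulay over $\Q$, while for every prime $p$ one of
them is not Cohen-Macaulay in characteristic $p$. In particular, the
intervals of a Koszul monoid need not be shellable.
\end{rem}

\begin{proof}[Proof of Theorem B]
Let $T=\Z\langle g_1,\dots,g_n\rangle$ and $d_i=\deg g_i$, and let
$f_1,\dots,f_m$ be the relations of $G$. As a right module over
$T\otimes T^{\mathrm{op}}$, the ring $G$ is the cokernel of the row
matrix $\psi$ with entries $g_i\otimes1-1\otimes g_i$ and
$f_j\otimes1$. With the grading convention of Lemma \ref{linear} we
obtain
$$
tH_{\Ker\psi_K}(t)=H_{G\otimes K}(t)-H_T(t)^2
\Bigl(1-\sum_it^{d_i}-\sum_jt^{\deg f_j}\Bigr).
$$
Both $T$ and $T^{\mathrm{op}}$ are free algebras. Sending the $i$-th
generator of each to the $d_i$-th power of a new variable embeds
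$T\otimes T^{\mathrm{op}}$ in a ring $\Lambda$ with $k=2$ factors. As in
the proof of Theorem \ref{gadget}, $\Lambda$ is a free left module over
this subring. Viewing $\psi$ as a matrix over $\Lambda$ therefore
multiplies the Hilbert series of its kernel by the rational function
$H_\Lambda/H_T^2$. Lemma \ref{linear} adds a third factor and multiplies
the series by $1/(1-t)$. Now Theorem \ref{gadget}, with $\ell=12$, and
Proposition \ref{simplicial} give the assertion.
\end{proof}

\begin{cor}
There is a normal simplicial affine monoid $S$ such that $P_{K[S]}(t)$
is transcendental over $\Q(t)$ for every field $K$. Over $\mathbb C$,
the algebra $K[S]$ is the ring of invariants of a finite abelian group
acting linearly on a polynomial ring.
\end{cor}

\begin{proof}
We use an example of Shearer \cite{Sh}. Let $G$ have generators $a,b,c$
of degrees $1,1,2$, and relations $ac=ca$, $bc=aba$ and $b^2a=0$. A
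noncommutative Gr\"obner basis has the leading words $ac$, $bc$ and
$ba^nba^{n+1}$, $n\ge0$. So, over every field, the words
$c^ia^jba^{n_1}\cdots ba^{n_r}$ with $r\ge0$ and
$n_1\ge\dots\ge n_r\ge0$ form a basis, and
$$
H_{G\otimes K}(t)=\frac1{(1-t)(1-t^2)}\prod_{n\ge1}\frac1{1-t^n}.
$$
This series is transcendental since the unit circle is its natural
boundary. Now apply Theorem B. The monoid $S$ is the intersection of
$\frac1p\N^n$ with a sublattice of finite index in $\frac1p\Z^n$. Hence
$\mathbb C[S]$ is the ring of invariants of the character group of the
finite quotient.
\end{proof}

\begin{rem}
With Proposition \ref{curve} in place of Proposition \ref{simplicial},
the same proof shows that Theorem B also holds for projective monomial
curves.
\end{rem}

\end{document}
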